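# The Inaccessibility of Sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a regression with many controls is sparse under some way of dropping collinear columns, but the researcher does not know which. Exhaustive search then estimates the treatment coefficient as precisely as if the relevant controls were known. I show that, in the worst case, two broad classes of procedures realize none of this gain. The first contains the lasso, greedy selection, and estimators built on them. The second contains low-degree polynomials, the usual proxy for polynomial-time computation. Within both classes, ordinary least squares (OLS) is asymptotically minimax, including the constant, even when only $s=n^{\varepsilon}$ of the $p$ coefficients are non-zero. With Gaussian regressors of arbitrary covariance, no sample size polynomial in $s$ and $\log p$ lets these procedures improve on predicting zero. Earlier lower bounds of comparable generality stopped at $s^2$.

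## 1 Introduction

Kolesár, Müller and Roelsgaard (2023, KMR) document that sparsity-based estimates of a treatment effect react strongly to choices that leave OLS unchanged. Their leading example is the choice of which collinear controls to drop. They doubt that a data-driven method could adapt to the right representation in general. They recommend OLS when its efficiency loss is modest.

Statistically, adapting to the choice of dropped columns is free. Best subset selection on the full collinear matrix is efficient under the usual sparsity rate, with no condition on the design. The lasso is fast, but its guarantees need a restricted eigenvalue condition that collinear matrices can violate. The question is therefore whether some other tractable method can exploit sparsity without such a condition. For prediction, this is a long-standing open problem in learning theory (see Kelner et al., 2021, 2024).

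I give a negative answer for two large classes of procedures. Let the controls have rank $m$, with $m/n\to\rho$, and let at most $n^\varepsilon$ of them matter, for any small $\varepsilon>0$. The worst-case mean squared errors are asymptotically as follows.

| | Treatment coefficient, $\rho<1$ | Treatment coefficient, $m=n$ | Fitted values |
|---|---|---|---|
| Exhaustive search | $1/n$ | $1/n$ | at most $n^{\varepsilon+o(1)}$ |
| Best procedure in either class | $1/(n-m)$ | bounded away from zero | $m$ |
| OLS | $1/(n-m)$ | undefined | $m$ |

For these procedures, the sparsity assumption by itself is worth nothing, even when it holds exactly. The bounds rely on no conjecture. They do not cover every polynomial-time algorithm, a limitation I discuss in Section 4.4.

The results relate to three lines of work. First, hardness under standard complexity assumptions is known for algorithms that must output a sparse coefficient vector (Zhang, Wainwright and Jordan, 2014; Foster, Karloff and Thaler, 2015; Gupte, Vafa and Vaikuntanathan, 2024). Prediction and treatment effect estimation need no such output. Second, there are lower bounds for particular estimators, such as separable penalties (Zhang, Wainwright and Jordan, 2017) and the preconditioned lasso (Kelner et al., 2021). Third, and closest, Kelner et al. (2024) and Buhai, Ding and Tiegel (2024) give evidence that general efficient algorithms need about $s^2$ observations. They use a reduction from negatively spiked sparse principal components, supported by low-degree bounds. To my knowledge, this quadratic gap is the largest previously established at that level of generality. Here the gap exceeds every polynomial. Xie and Huang (2026) study different computational barriers, for linear functionals in well-conditioned designs.

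Section 2 sets up the problem and defines the two classes. Section 3 states the lower bounds. Section 4 gives the construction behind them, a random control matrix in which any given vector can be endowed with a sparse representation that the procedures cannot detect. Section 5 concludes. Proofs are in the appendices.

## 2 Sparsity under an unknown normalization

### 2.1 Setup

Consider the outcome and treatment equations
$$
Y=D\beta+W\gamma+U,\qquad D=W\delta+\tilde D, \tag{1}
$$
where $U$ and $\tilde D$ are independent $\mathcal N(0,I_n)$ vectors. The $n\times p$ matrix $W$ is non-random and has rank $m$, and $P$ is the projection onto its column space. In this model, limits are taken with $m/n\to\rho\in(0,1]$.

Let $\mathcal M(P,p,s)$ collect all $(W,\beta,\gamma,\delta)$ such that $W$ has $p$ columns and projection matrix $P$, $|\beta|\le1$, and $\gamma$ and $\delta$ are supported on a common set of at most $s$ columns. Any linearly independent set of columns extends to a basis. The class thus describes the models that are sparse under at least one way of dropping collinear columns.

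If $n-m>2$, OLS estimates $\beta$ with mean squared error $1/(n-m-2)$. If $\beta=0$ is known, the OLS fit satisfies $E\|PY-W\gamma\|^2=m$. Exhaustive search does better. Let $\hat Y$ and $\hat D$ be the least squares fits of $Y$ and $D$ on their respective best sets of $s$ columns. Let $\hat\beta_*$ be the coefficient from regressing $Y-\hat Y$ on $D-\hat D$, truncated to $[-1,1]$. The following benchmark is standard.

**Lemma 1.** *If $s\ge1$ and $s\log p=o(\sqrt n)$, then uniformly over $\mathcal M(P,p,s)$,*
$$
E(\hat\beta_*-\beta)^2\le\frac{1+o(1)}{n},\qquad E\|\hat Y-EY\|^2=O(s\log p).
$$

### 2.2 Two classes of procedures

Both classes are indexed by an integer $d\ge2$. Both allow independent randomization and unlimited computation on $(Y,D,P)$, so both contain OLS. Only the use of the individual controls is restricted.

**Definition 1.** A *selection procedure of order $d$* is based on a rule that assigns to each $\mathcal C\subseteq\{1,\dots,p\}$ a set $S(\mathcal C)\subseteq\mathcal C$ with at most $n^d$ elements. The rule uses only $(Y,D,P)$ and the columns in $\mathcal C$. For all $\mathcal C\subseteq\mathcal C'$, it satisfies:

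(a) if $S(\mathcal C')\subseteq\mathcal C$, then $S(\mathcal C)=S(\mathcal C')$;

(b) if $S(\mathcal C')\ne S(\mathcal C)$, then $S(\mathcal C\cup T)\ne S(\mathcal C)$ for some $T\subseteq\mathcal C'$ with $|T|\le d$.

The output is an arbitrary function of $(Y,D,P)$ and of the indices and values of the columns in $S(\{1,\dots,p\})$.

Condition (a) says that removing unselected controls changes nothing. Condition (b) says that if additional controls change the selection, then some $d$ of them already do. The conditions are modeled on the axioms for violator spaces (Gärtner et al., 2008).

The lasso satisfies them when its solution is unique, because its optimality conditions are checked one column at a time. An arbitrarily small random perturbation of the penalty loadings ensures uniqueness almost surely. The conditions also hold for any search that repeatedly retrieves the best $d$ columns according to an arbitrary, adaptively chosen score, with ties broken by index. Applying several rules in sequence and pooling their selections preserves (a) and (b). The class therefore includes post-double selection (Belloni, Chernozhukov and Hansen, 2014), the debiased lasso with a lasso treatment equation, stepwise regression, and boosting. Any of these may be followed by exhaustive search among the selected controls.

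**Definition 2.** A *polynomial procedure of order $d$* is one for which each output coordinate is a finite sum of terms
$$
\varphi(Y,D,P,W_T)\,M(W).
$$
Here $\varphi$ is an arbitrary function, $W_T$ consists of at most $d$ columns, and $M$ is a monomial in the entries of $W$ of degree at most $d\log p/\log n$.

These procedures can aggregate weak evidence across all controls. Polynomials with degree of order $\log p$ capture spectral methods and many iterative algorithms, and are the customary proxy for polynomial time (Hopkins, 2018; Kunisky, Wein and Bandeira, 2019). Taking $d=\lfloor(\log n)^2\rfloor$ allows a degree of larger order than $\log p$.

I call a procedure of either kind a *procedure of order $d$*.

## 3 Efficiency gains are out of reach

The first result shows that these procedures cannot improve on OLS, whatever the column space of the controls.

**Theorem 1.** *Fix $\varepsilon\in(0,1/2)$, and let $2\le d\le(\log n)^2$. There are a constant $C=C(\varepsilon)$ and a sequence $p\le n^{d^C}$ with the following property. For any projections $P$ of rank $m$, and any procedures $\hat\beta$ and $\hat g$ of order $d$,*
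$$
\sup_{\mathcal M(P,p,n^\varepsilon)}E(\hat\beta-\beta)^2\ge\frac{1-o(1)}{n-m+10},
\qquad
\sup_{\mathcal M(P,p,n^\varepsilon)}E\|\hat g-W\gamma\|^2\ge(1-o(1))\,m.
$$
*The second bound holds even if it is known that $\beta=0$ and $\delta=0$.*

For fixed $d$, the number of controls is polynomial in $n$. For every permitted $d$, $\log p$ is at most a power of $\log n$. Hence $s\log p=n^{\varepsilon+o(1)}$, and Lemma 1 applies to the same class of models. The variance ratio between the best procedure of order $d$ and exhaustive search converges to $1/(1-\rho)$. This is the entire gain that KMR calculate sparsity could deliver under homoskedasticity.

The second result treats the random design problem studied in learning theory. Let $W_1,\dots,W_{n+1}$ be independent $\mathcal N(0,\Sigma)$ vectors, forming the rows of $W$. We observe $W$ and $Y_i=W_i'\gamma+U_i$ for $i\le n$, and wish to predict $W_{n+1}'\gamma$.

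**Theorem 2.** *Fix $\varepsilon\in(0,1/2)$, and let $2\le d\le(\log n)^2$. There are $C=C(\varepsilon)$ and $p\le n^{d^C}$ such that every predictor $\hat y$ of order $d$ satisfies*
$$
\sup E(\hat y-W_{n+1}'\gamma)^2\ge1-o(1).
$$
*The supremum is over covariance matrices $\Sigma$ and vectors $\gamma$ with $\|\gamma\|_0\le n^\varepsilon$ and $\gamma'\Sigma\gamma\le1$.*

Predicting zero has risk at most one. Since $n\ge(s\log p)^{1/(2\varepsilon)}$ for large $n$, and $\varepsilon$ is arbitrary, no sample size polynomial in $s$ and $\log p$ suffices to do better.

## 4 Sparse representations can be hidden

Both theorems follow from a statement about an $m\times p$ random matrix $A$. In it, Definitions 1 and 2 are applied with $A$ in place of $W$, with $m$ in place of $n$, and with no other data.

**Theorem 3.** *Fix $\varepsilon\in(0,1/2)$. There is a constant $C=C(\varepsilon)$ such that the following holds for all large $m$ and all $2\le d\le(\log m)^3$. For some $p\le m^{d^C}$, there are a distribution $\mathbb P_0$ of $A$ and, for every $\theta=(\theta_1,\theta_2)\in[-\frac12,\frac12]^{m}\times[-\frac12,\frac12]^{m}$, a distribution $\mathbb P_\theta$ of $(A,\gamma,\delta)$. Under all of them the first $m$ columns of $A$ form the identity matrix, and:*

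*(i) Under $\mathbb P_\theta$, the vectors $\gamma$ and $\delta$ are supported on a common set of at most $m^\varepsilon$ columns, and*
$$
\max\{\|A\gamma-\theta_1\|_\infty,\ \|A\delta-\theta_2\|_\infty\}\le m^{-10}.
$$

*(ii) The laws of the output of any selection procedure of order $d$ under $\mathbb P_\theta$ and $\mathbb P_0$ are within $m^{-10}$ in total variation.*

*(iii) Any real-valued polynomial procedure $f$ of order $d$ satisfies*
$$
|E_\theta f-E_0f|\le m^{-10}(E_0f^2)^{1/2},\qquad E_\theta f^2\ge(1-m^{-10})E_0f^2 .
$$

The reference distribution $\mathbb P_0$ does not depend on $\theta$, while the procedures in (ii) and (iii) may. So an arbitrary control function can be made sparse without a procedure of order $d$ noticing, even if the procedure is told the function.

As in Kelner et al. (2024) and Buhai, Ding and Tiegel (2024), the signal is the small remainder left when a few columns nearly cancel. Cancellation among $s$ columns forces correlations of order $1/s$. Among otherwise independent columns, these become visible once $m$ is much larger than $s^2$. The construction avoids this obstacle by cancelling repeatedly, in layers, with the dimension growing only moderately at each layer.

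### 4.1 A network with shared keys

Set
$$
L=\lceil2/\varepsilon\rceil,\quad t=4^{L-1},\quad h=8L(L+13)td,\quad k=\lfloor m^\varepsilon/2\rfloor,\quad Q=m^{L+11}.
$$
The network has layers $V_0,\dots,V_L$ of sizes $n_\ell=\min\{m,k\lfloor\sqrt k\rfloor^\ell\}$. For large $m$, we have $n_0=k$, $n_1=k\lfloor\sqrt k\rfloor$, $n_L=m$, and $n_{\ell+1}\le\sqrt k\,n_\ell$. Each node $o\in V_{\ell+1}$ has four incoming edges $(o,1),\dots,(o,4)$. Their tails, the parents of $o$, lie in $V_\ell$ and need not be distinct. Lemma 3 in Appendix A specifies the choice of parents. The edge set $\mathcal E$ has at most $4Lm$ elements.

Let $q\ge k$ be a prime, fixed in (5) below, and identify $V_0$ with $k$ distinct elements of the field $\mathbb F_q$. The *address* $z_c$ of $c\in V_0$ is $c$ itself. The address of a later node is the concatenation of its parents' addresses, so it has length $4^\ell$ in layer $\ell$.

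A *key* is a symmetric polynomial over $\mathbb F_q$ in $t$ variables, of degree at most $h$ in each. Keys form a vector space $\mathcal T$ of dimension $N=\binom{h+t}{t}$. Define
$$
H_c=\{\tau\in\mathcal T:\tau(z_c,\cdot)\text{ is the zero polynomial}\}\quad(c\notin V_L),\qquad H_c=\mathcal T\quad(c\in V_L).
$$
The coset $\tau+H_c$ represents what node $c$ knows about the key $\tau$. This is the key distribution scheme of Blom (1985) and Blundo et al. (1993). It has three properties that I use.

1. If $c$ is a parent of $o$, then $H_c\subseteq H_o$, by symmetry.
2. If $c\notin V_L$, then $H_c\ne\mathcal T$, since constants are keys.
3. If $c\in V_0$, then $\tau(z_c,\cdot)$ is symmetric in $t-1$ variables, so

$$
\operatorname{codim}H_c\le N_0:=\binom{h+t-1}{t-1}=\frac{tN}{h+t}\le\frac{N}{8L(L+13)d}. \tag{2}
$$

For an edge $e$ with tail $c$, write $H_e=H_c$.

### 4.2 The control matrix

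A *position* is a pair $(e,\sigma)$ of an edge and a coset $\sigma$ of $H_e$. A table $X$ assigns a complex $Q$th root of unity $X_{e,\sigma}$ to each position.

For $1\le\ell\le L$, define a matrix $B_\ell$. Its columns are indexed by pairs $(c,\sigma)$ with $c\in V_{\ell-1}$ and $\sigma\in\mathcal T/H_c$. Its rows are indexed by pairs $(o,\sigma')$ with $o\in V_\ell$ and $\sigma'\in\mathcal T/H_o$. The entries are
$$
B_\ell[(o,\sigma'),(c,\sigma)]=1\{\sigma\subseteq\sigma'\}\sum_{e:\,c\to o}X_{e,\sigma}.
$$
The product $B=B_L\cdots B_1$ has $m$ rows. Set
$$
A=[\,I_m,\ \operatorname{Re}B,\ \operatorname{Im}B\,].
$$
Under $\mathbb P_0$, the entries of $X$ are independent and uniform.

### 4.3 Planting a representation

To define $\mathbb P_\theta$, draw $u_c$ uniformly on the unit circle for each $c\notin V_L$. For $o\in V_L$, put $u_o=\theta_{1o}+i\theta_{2o}$. For each $o\notin V_0$, draw a uniform angle $\phi_o$. All draws are independent. Write $u_oe^{-i\phi_o}/m=a+ib$, and set
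$$
\zeta_{o,1},\zeta_{o,2}=e^{i(\phi_o\pm\arccos(a/2))},\qquad
\zeta_{o,3},\zeta_{o,4}=ie^{i(\phi_o\pm\arccos(b/2))}. \tag{3}
$$
These four numbers have modulus one, and their sum is $(a+ib)e^{i\phi_o}=u_o/m$. For an edge $e$ with tail $c$, let $x_e=\zeta_e/u_c$, and let $\tilde x_e$ be the nearest $Q$th root of unity.

Now draw an independent uniform key $\tau$. Call the positions $(e,\tau+H_e)$ *planted*, so that there is one for each edge. Set $X_{e,\tau+H_e}=\tilde x_e$, and leave all other entries independent and uniform.

Let $v_\ell$ be the vector that equals $u_c$ at $(c,\tau+H_c)$ for $c\in V_\ell$, and zero elsewhere. Without rounding, (3) gives
$$
B_\ell v_{\ell-1}=v_\ell/m,\qquad\text{and hence}\qquad B(m^Lv_0)=\theta_1+i\theta_2. \tag{4}
$$
The vector $v_0$ has only $k$ non-zero entries. The real and imaginary parts of (4) define $\gamma$ and $\delta$.

### 4.4 Discussion

The representation is hidden for two reasons. Because of the random phases, the planted entries on any set of edges without cycles look independent and uniform, up to a bounded likelihood ratio. And partial knowledge of the key locates the planted entries only on a set of edges with few cycles. A partial guess therefore cannot be confirmed, while the number of complete keys is a high power of $p$.

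The results have two limitations. First, I do not prove hardness for all polynomial-time algorithms, nor derive it from a standard cryptographic assumption. Low-degree bounds are evidence for such hardness, but the inference has known exceptions (Holmgren and Wein, 2021). I conjecture that for $d=\lfloor(\log m)^2\rfloor$, no polynomial-time algorithm distinguishes $\mathbb P_\theta$ from $\mathbb P_0$.

Second, these are worst-case results. The exponent $C$ is very large, and the relevant controls are nearly collinear, with coefficients of polynomial size. The theorems rule out a general guarantee. They do not say that a particular empirical design is hard.

## 5 Conclusions

KMR ask users of sparsity-based estimators to explain why their control matrix should admit a sparse representation. The results here show that such an explanation, even if correct, is not enough. Under exact and extreme sparsity, selection procedures and low-degree polynomials have no better worst-case precision than OLS. A claim of greater precision from these methods needs a further restriction, such as one on the conditioning of the controls or the size of their coefficients.

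## Appendix A. Auxiliary results

Throughout, $m$ is large, and constants depend only on $\varepsilon$. The quantities $h$ and $N\le(h+1)^t$ are bounded by powers of $\log m$. Define
$$
F_\tau=\{e\in\mathcal E:\tau\in H_e\},\qquad\mathcal F=\{F_\tau:\tau\in\mathcal T,\ \tau\ne0\}.
$$
For $F\subseteq\mathcal E$, consider the bipartite multigraph formed by the edges of $F$ that enter $V_\ell$. Let $R_\ell(F)$ be its cycle rank, the least number of edges whose removal leaves a forest.

**Lemma 2.** *Let $H_1,\dots,H_M$ be subspaces of a vector space of dimension $r$. As $\tau$ ranges over the space, the set $\{j:\tau\in H_j\}$ takes at most $(M+1)^r$ values.*

*Proof.* Such a set $J$ equals $\{j:H_j\supseteq\bigcap_{i\in J}H_i\}$, so it is determined by the intersection. The intersection is attained by at most $r$ of the subspaces. ∎

**Lemma 3.** *For every prime $q\ge k$, the parents can be chosen so that $R_\ell(F)\le21N/\varepsilon$ for all $F\in\mathcal F$ and $1\le\ell\le L$.*

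*Proof.* Choose all parents independently and uniformly, one layer at a time. Let $\alpha_\ell=8^\ell h/k$.

*Step 1.* I claim that with probability tending to one, the following holds for all $\ell<L$. Every non-zero polynomial in $4^\ell$ variables, of degree at most $h$ in each, vanishes at the addresses of at most $\alpha_\ell n_\ell$ nodes of $V_\ell$.

For $\ell=0$, this is the bound on the number of roots. Suppose it holds for $\ell$, and take a non-zero polynomial in four blocks of $4^\ell$ variables. Substitute the addresses of four independent uniform nodes of $V_\ell$, one block at a time. Each substitution turns a non-zero polynomial into zero with probability at most $\alpha_\ell$, as is seen by considering one non-zero coefficient of the remaining variables.

The number of zeros in $V_{\ell+1}$ is thus binomial with success probability at most $4\alpha_\ell$. By Chernoff's bound, it exceeds $8\alpha_\ell n_{\ell+1}$ with probability at most $\exp(-4\alpha_\ell n_{\ell+1}/3)\le e^{-\lfloor\sqrt k\rfloor}$. By Lemma 2, the polynomials have at most $(m^4+1)^{(h+1)^t}=e^{o(\sqrt k)}$ distinct zero sets in $V_\ell^4$. A union bound proves the claim.

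Apply the claim to a non-zero coefficient of a key $\tau\ne0$, viewed as a polynomial in its last $t-4^\ell$ variables. It shows that
$$
J=\{c\in V_\ell:\tau\in H_c\}
$$
has at most $\alpha_\ell n_\ell$ elements. By Lemma 2, there are at most $(m+1)^N$ such sets. They do not depend on the edges entering $V_{\ell+1}$.

*Step 2.* Fix $J\subseteq V_\ell$ with $|J|\le\alpha_\ell n_\ell$, and let $R$ be the cycle rank of the edges from $J$ to $V_{\ell+1}$. Put $w=\lfloor k^{1/8}\rfloor$. The number of $\mathbb Z_w$-valued functions on these edges that sum to zero at every vertex is $w^R$.

Let $\xi_c$ be independent uniform $w$th roots of unity. Define $\xi_c^{(0)}=1$, and $\xi_c^{(a)}=\xi_c^a1\{c\in J\}$ for non-zero $a\in\mathbb Z_w$. Taking expectations over $\xi$ enforces the constraints at the tails. Thus, with $c(o,j)$ the tail of $(o,j)$,
$$
w^R=E_\xi\prod_{o\in V_{\ell+1}}\ \sum_{\substack{a\in\mathbb Z_w^4\\a_1+\dots+a_4=0}}\ \prod_{j=1}^4\xi^{(a_j)}_{c(o,j)} .
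$$
Averaging over the parents replaces each factor $\xi^{(a)}_{c(o,j)}$ by $\bar\xi^{(a)}=n_\ell^{-1}\sum_c\xi_c^{(a)}$. Every non-zero $a$ in the sum has at least two non-zero coordinates. Therefore
$$
Ew^R\le E\Big(1+w^3\max_{a\ne0}|\bar\xi^{(a)}|^2\Big)^{n_{\ell+1}}
\le\sum_{a\ne0}E\exp\big(w^3n_{\ell+1}|\bar\xi^{(a)}|^2\big).
$$
The real and imaginary parts of $n_\ell\bar\xi^{(a)}$ are sums of $|J|$ independent centered variables in $[-1,1]$. Any such sum $S$ satisfies $Ee^{\lambda S^2}\le(1-2\lambda|J|)^{-1/2}$ when $0\le2\lambda|J|<1$. By the Cauchy–Schwarz inequality, each term on the right is at most $(1-4w^3\sqrt k\,\alpha_\ell)^{-1/2}$. This is at most 2, because $w^3\sqrt k\,\alpha_\ell\le8^Lhk^{-1/8}\to0$.

Hence $Ew^R\le2w$. Since $w\ge m^{\varepsilon/10}$, Markov's inequality gives $\Pr(R>21N/\varepsilon)\le2m^{-2N}$. A union bound over the layers and the sets $J$ completes the proof. ∎

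**Lemma 4.** *For every $\theta$ and every $F\subseteq\mathcal E$, the density of $(\tilde x_e)_{e\in F}$ with respect to the uniform distribution is at most $4^LQ^{R_1(F)+\dots+R_L(F)}$.*

*Proof.* Given $u_o$, the argument of each $\zeta_{o,j}$ in (3) is $\phi_o$ plus a periodic function of $\phi_o$ with derivative bounded by $1/m$. So the density of $\zeta_{o,j}$ with respect to the uniform law on the circle is at most $(1-1/m)^{-1}$.

Prescribing $\tilde x_e$ confines $x_e$ to an arc of measure $1/Q$. Let $F_\ell$ be the edges of $F$ entering $V_\ell$, and let $G_\ell$ be the event that their constraints hold. Condition on all $u_c$ in layers $\ell,\dots,L$ and all $\phi_o$ in layers $\ell+1,\dots,L$. This determines $G_{\ell+1},\dots,G_L$.

Discard $R_\ell(F)$ constraints so that the rest of $F_\ell$ is a forest, and remove its leaves one at a time. If the leaf is a tail $c$, then $u_c$ enters only one remaining constraint, and integrating it out gives a factor $1/Q$. If the leaf is a head $o$, then $\phi_o$ enters only one remaining constraint, and integrating it out gives a factor of at most $(1-1/m)^{-1}/Q$. There are at most $m$ heads, and $(1-1/m)^{-m}\le4$. Hence
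$$
\Pr(G_\ell\cap\dots\cap G_L)\le4Q^{R_\ell(F)-|F_\ell|}\Pr(G_{\ell+1}\cap\dots\cap G_L).
$$
Iterating over $\ell$ gives the result. ∎

By Lemmas 2–4, there is a constant $C_1\ge20$, not depending on $q$, such that $K=m^{C_1N}$ bounds both $|\mathcal F|$ and the density of $(\tilde x_e)_{e\in F}$ for every $F\in\mathcal F$. Fix a prime
$$
q\in[K^5,2K^5], \tag{5}
$$
and a network as in Lemma 3. Since $N\ge d$, we have $K\ge m^{20d}$.

## Appendix B. Proofs

**Proof of Lemma 1.** Let $\xi=\max_{|S|\le2s}(\|P_SU\|+\|P_S\tilde D\|)$, where $P_S$ projects onto the columns in $S$. Chi-square tail bounds and a union bound give $E\xi^2=O(s\log p)$. They also give $\xi^2=O(s\log p)$ and $\|\tilde D\|^2=n(1+o(1))$ outside an event of probability $O(n^{-2})$.

The errors $a=\hat D-ED$ and $b=\hat Y-EY$ each lie in the span of $2s$ columns. Optimality of the fits gives $\|a\|^2\le2\tilde D'a$ and $\|b\|^2\le2(\beta\tilde D+U)'b$. Thus $\|a\|,\|b\|\le2\xi$, which proves the second claim. Before truncation,
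$$
\hat\beta_*-\beta=\frac{(\tilde D-a)'(U-b+\beta a)}{\|\tilde D-a\|^2}=\frac{\tilde D'U+O(\xi^2)}{\|\tilde D\|^2+O(\xi^2)}.
$$
The first claim follows, since $E(\tilde D'U)^2=n$ and the truncated loss is at most 4. ∎

**Proof of Theorem 3.** By (2) and (5),
$$
p\le m+2kq^{N_0}\le q^{2N_0}\le m^{d^C} \tag{6}
$$
for a suitable $C$.

*Part (i).* Each coordinate of $Bv_0$ is a sum over $4^L$ paths. Each term is a product of $L$ planted entries and a number of modulus one. Rounding moves each entry by at most $\pi/Q$. The error in the second identity of (4) is therefore at most $m^L4^LL\pi/Q\le m^{-10}$ in each coordinate. The real and imaginary parts use the same $2k\le m^\varepsilon$ columns of $A$.

For the remaining parts, define the *cone* of a column with index $(c,\sigma)$. It is the set of positions $(e,\sigma+H_e)$ for which the tail of $e$ is $c$ or a descendant of $c$. The identity columns have empty cones. A column is a function of the table entries in its cone, and a cone has at most $|\mathcal E|$ positions.

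By (2), the subspaces $H_c$ of any $d$ nodes of $V_0$ share a non-zero key, which also lies in the subspaces of their descendants. It follows that
$$
\text{the cones of any $d$ columns involve only edges in a single }F\in\mathcal F. \tag{7}
$$

Under $\mathbb P_0$, also draw a uniform key $\tau$, independent of $X$. Let $X_{-\tau}$ denote the entries at positions that are not planted. Then $(\tau,X_{-\tau})$ has the same law under $\mathbb P_0$ and $\mathbb P_\theta$. Given this pair, the planted entries are uniform under $\mathbb P_0$ and distributed as $\tilde x$ under $\mathbb P_\theta$.

*Part (ii).* The argument adapts the sampling idea of Clarkson (1995). Let $\mathcal C$ be the set of columns whose cones contain no planted position, and write $S^*=S(\{1,\dots,p\})$. A given position is planted with probability at most $1/q$. Under $\mathbb P_0$, $S^*$ is independent of $\tau$, so
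$$
\mathbb P_0(S^*\not\subseteq\mathcal C)\le\eta:=m^d|\mathcal E|/q .
$$

For $F\in\mathcal F$, let $G_F$ be the event that $S(\mathcal C\cup T)\ne S(\mathcal C)$ for some set $T$ of at most $d$ columns whose cones involve only edges in $F$. If $S^*\subseteq\mathcal C$, condition (a) makes both selections equal to $S^*$. Thus $\mathbb P_0(G_F)\le\eta$. Given $(\tau,X_{-\tau})$, the event $G_F$ depends only on the planted entries on $F$. The density bound then gives $\mathbb P_\theta(G_F)\le K\eta$.

By condition (b) and (7), $S^*=S(\mathcal C)$ unless some $G_F$ occurs. So $S^*\neq S(\mathcal C)$ has probability at most $K^2\eta$ under $\mathbb P_\theta$, and at most $\eta$ under $\mathbb P_0$. The set $S(\mathcal C)$ and the values of its columns are functions of $(\tau,X_{-\tau})$. The total variation distance is therefore at most $(K^2+1)\eta\le m^{-10}$.

*Part (iii).* Let $r=\lfloor Ld\log p/\log m\rfloor$. Call a set of positions a *view* if it is the union of at most $d$ cones and at most $r$ further positions. By (6), a view has at most $m^2$ elements. Each non-constant entry of $A$ is a linear combination of products of $L$ table entries or their conjugates. Hence $f$ is a sum of functions that each depend on one view.

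Expand $f=\sum_af_a\chi_a$ in the characters $\chi_a=\prod_jX_j^{a_j}$, where $j$ runs over positions and $a_j\in\mathbb Z_Q$. The characters are orthonormal under $\mathbb P_0$, and $f_a=0$ unless $a$ is supported in a view. Write $\|\cdot\|$ for the $L^2(\mathbb P_0)$ norm.

For a key $\tau$, split $a$ into its restriction $a^\tau\in\mathbb Z_Q^{\mathcal E}$ to the planted positions and the remainder $a^{-\tau}$. For $b\in\mathbb Z_Q^{\mathcal E}$, define
$$
\nu(b)=E\prod_e\tilde x_e^{\,b_e},\qquad\kappa(b)=\operatorname{codim}\bigcap_{e:\,b_e\ne0}H_e .
$$
Then $1\le\kappa(b)\le N$ for $b\ne0$. Let $\mathcal B$ be the set of non-zero $b$ that equal $a^\tau$ for some key $\tau$ and some $a$ supported in a view. I first establish two bounds.

The first is
$$
\Gamma:=\sum_{b\in\mathcal B}q^{-\kappa(b)/2}|\nu(b)|^2\le1. \tag{8}
$$
By Parseval's identity, the sum of $|\nu(b)|^2$ over all $b$ supported in an edge set equals the second moment of the density of $\tilde x$ on that set. This is at most the maximum of the density.

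If $\kappa(b)<N$, then $b$ is supported in some $F\in\mathcal F$. These terms contribute at most $K^2q^{-1/2}$.

Now suppose $\kappa(b)=N$. By (7), $b$ is supported in $F\cup F'$ for some $F\in\mathcal F$ and some $F'$ with $|F'|\le r$. There are at most $K(|\mathcal E|+1)^r$ such pairs, and the density on each union is at most $KQ^r$. By (2) and (6),
$$
r\log\big((|\mathcal E|+1)Q\big)\le L(L+13)d\log p\le2L(L+13)dN_0\log q\le\tfrac N4\log q .
$$
These terms thus contribute at most $K^2q^{-N/4}\le K^2q^{-1/2}$. Together with (5), this proves (8).

The second bound is that, for any $a$ supported in a view,
$$
E_\tau\big[q^{\kappa(a^\tau)/2}1\{a^\tau\ne0\}\big]\le2m^2q^{-1/2}. \tag{9}
$$
Indeed, if $\kappa(a^\tau)=j\ge1$, then the support of $a$ contains a set of at most $j$ planted positions whose subspaces intersect in codimension $j$. There are at most $m^{2j}$ candidate sets. Each is entirely planted with probability at most $q^{-j}$. The left side of (9) is therefore at most $\sum_{j\ge1}(m^2q^{-1/2})^j$.

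To combine the bounds, I condition on the location of the planted structure and use Jensen's inequality, in the spirit of Schramm and Wein (2022). Let
$$
g_\tau=E_\theta[f\mid\tau,X_{-\tau}]=\sum_{a:\,a^\tau=0}f_a\chi_a+\Delta_\tau,\qquad
\Delta_\tau=\sum_{a:\,a^\tau\ne0}f_a\nu(a^\tau)\chi_{a^{-\tau}} .
$$
Group the terms of $\Delta_\tau$ by $a^{-\tau}$. Within a group, each $b\in\mathcal B$ occurs at most once as $a^\tau$. The Cauchy–Schwarz inequality within groups gives
$$
\|\Delta_\tau\|^2\le\Gamma\sum_{a:\,a^\tau\ne0}q^{\kappa(a^\tau)/2}|f_a|^2 .
$$
Also, $\|f-g_\tau\|^2\le2\sum_{a:\,a^\tau\ne0}|f_a|^2+2\|\Delta_\tau\|^2$. By (8) and (9),
$$
E_\tau\|f-g_\tau\|^2\le8m^2q^{-1/2}\|f\|^2\le m^{-22}\|f\|^2 .
$$
Since $E_\theta f=E_\tau E_0g_\tau$, the first inequality in (iii) follows. For the second, Jensen's inequality and the triangle inequality yield
$$
E_\theta f^2\ge E_\tau\|g_\tau\|^2\ge(1-m^{-11})^2\|f\|^2\ge(1-m^{-10})\|f\|^2 .\qquad∎
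$$

**Proof of Theorems 1 and 2.** For Theorem 1, let $Z$ be an $n\times m$ matrix with orthonormal columns and $ZZ'=P$. For Theorem 2, put $m=n^2$, and let $Z$ be $(n+1)\times m$ with independent standard normal entries. In both cases, apply Theorem 3 with $\varepsilon/2$ and $2d$, and set $W=ZA$.

After enlarging $C$, we have $p\le n^{d^C}$, and the sparsity is at most $n^\varepsilon$. The column space of $W$ is that of $Z$. In the second case, the rows of $W$ given $A$ are independent $\mathcal N(0,A'A)$. For fixed $(Z,Y,D)$, a procedure of order $d$ in $W$ is a procedure of order $2d$ in $A$, because $n^d\le m^{2d}$ and $\log m\le2\log n$.

*Step 1: Bayes risks without sparsity.* Replace $W\gamma$ and $W\delta$ by $Z\vartheta_1$ and $Z\vartheta_2$, and call this the dense model. Consider three targets $\psi$, each with its own prior. Let $r_n$ denote the Bayes risk, given $Z$ and the observed outcomes and treatments.

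For $\psi=\beta$, give $\beta$ the density $\cos^2(\pi\beta/2)$ on $[-1,1]$. Let $\vartheta_2$ and $\vartheta_1+\beta\vartheta_2$ be $\mathcal N(0,nI_m)$, independent of each other and of $\beta$. After a rotation, $(D,Y)$ consists of $n$ independent centered normal pairs, given $\beta$. Of these, $n-m$ have covariance
$$
\Omega(\beta)=\begin{pmatrix}1&\beta\\\beta&1+\beta^2\end{pmatrix}
$$
and Fisher information one. The other $m$ have covariance $nI_2+\Omega(\beta)$ and information at most $\|\partial_\beta\Omega\|_F^2/(2n^2)\le3/n^2$. The van Trees inequality (Gill and Levit, 1995) bounds the Bayes risk below by the reciprocal of the sum of the expected Fisher information and the information of the prior, here $\pi^2$. Thus $r_n\ge1/(n-m+10)$ for large $n$.

For $\psi=Z\vartheta_1$, take $\beta=0$, $\vartheta_2=0$ and $\vartheta_1\sim\mathcal N(0,nI_m)$. Then $r_n=mn/(n+1)$.

For Theorem 2, take $\psi=Z_{n+1}'\vartheta_1$, with $\vartheta_2=0$ and $\vartheta_1\sim\mathcal N(0,(1-n^{-1/2})I_m/m)$. The data are uninformative about the part of $\vartheta_1$ orthogonal to the first $n$ rows of $Z$. So $r_n\ge(1-n^{-1/2})(m-n)/m\to1$.

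*Step 2: transfer to the sparse model.* Let $G_1$ be the event that $\|\vartheta_1\|_\infty,\|\vartheta_2\|_\infty\le n/2$. For Theorem 2, include in $G_1$ the requirement $\|\vartheta_1\|^2\le1-n^{-1/2}/2$. Let $G$ be the event that $G_1$ holds and, in the dense model,
$$
\|Z\|_{\mathrm{op}}\le3n,\qquad\|U\|,\|\tilde D\|\le n,\qquad\|\psi\|_\infty\le n^2 .
$$
In all three cases, $\Pr(G^c)\le e^{-cn}$ for some $c>0$.

On $G_1$, put $\theta=(\vartheta_1,\vartheta_2)/n$ and draw $(A,\gamma,\delta)$ from $\mathbb P_\theta$. Generate data from the sparse model with coefficients $n\gamma$ and $n\delta$. By Theorem 3(i), these parameters belong to the class over which the supremum is taken.

On $G$, the control functions and the target differ from their dense counterparts by at most $3n^2m^{-19/2}\le n^{-7}$ in Euclidean norm. The density of the data in the sparse model is then at least $1-O(n^{-6})$ times the density in the dense model. Writing $\mathcal R$ for the worst-case risk of the procedure $\hat\psi$, we obtain
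$$
\mathcal R^{1/2}\ge(1-o(1))\Big(E\big[1_G\,E_\theta\|\hat\psi-\psi\|^2\big]\Big)^{1/2}-n^{-7}. \tag{10}
$$
Here the outer expectation is under the dense Bayesian model, and the inner one is over $A$ alone.

Let $\bar\psi$ be $\hat\psi$ with its coordinates truncated to $[-n^2,n^2]$. On $G$, truncation does not increase the loss. For a polynomial procedure, apply Theorem 3(iii) to each coordinate of $\hat\psi-\psi$, and then truncate. For a selection procedure, truncate first, and then apply Theorem 3(ii). In either case, on $G$,
$$
E_\theta\|\hat\psi-\psi\|^2\ge(1-o(1))E_0\|\bar\psi-\psi\|^2-4n^5m^{-10}.
$$
Under $\mathbb P_0$, the matrix $A$ is independent of everything in the dense model. So $\bar\psi$ is a randomized estimator in that model, and its Bayes risk is at least $r_n$. The contribution of $G^c$ to this risk is exponentially small, since $\bar\psi$ and the fourth moments of $\psi$ are polynomially bounded. As $r_n$ is at least of order $1/n$, (10) gives $\mathcal R\ge(1-o(1))r_n$. Step 1 now yields all three bounds. ∎
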